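\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title{Stability of contact discontinuities and rarefaction waves of arbitrary
strength for the Navier-Stokes-Fourier system in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a viscous, heat-conducting ideal gas on the real line whose end
states are joined by a Riemann solution without shocks and without vacuum.
Our first main result is the asymptotic stability of the corresponding
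pattern, made of a viscous contact wave and two rarefaction waves, with no
restriction on the strength of the waves or on the adiabatic exponent. The
transport coefficients are constant, and the perturbation may be arbitrarily
large in $H^1$ provided that the initial pattern is wide enough. The proof uses
an effective temperature which decouples from the sound waves, together with
density bounds drawn from a primitive of the momentum equation.

Our second main result gives the same conclusion for small $H^1$ perturbations
when the viscosity and the conductivity are arbitrary smooth positive functions
of the temperature.
\end{abstract}

\section{Introduction}

\subsection{Presentation of the model}

In the mass-Lagrangian coordinate $x\in\mathbb R$, the Navier-Stokes-Fourier
system (NSF below) for an ideal polytropic gas is
\begin{equation}
\left\{
\begin{array}{l}
v_t=u_x,\\[2pt]
u_t+p_x=(\mu u_x/v)_x,\\[2pt]
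c_v\theta_t+pu_x=(\kappa\theta_x/v)_x+\mu u_x^2/v,
\end{array}
\right.
\qquad p=\frac{\theta}{v}.
\label{NSF}
\end{equation}
The unknown $z=(v,u,\theta)$ gathers the specific volume, the velocity and the
temperature, into which we have absorbed the gas constant. The number $c_v>0$
is arbitrary, and we put $c_p=c_v+1$ and $\gamma=c_p/c_v$. The viscosity
$\mu=\mu(\theta)$ and the conductivity $\kappa=\kappa(\theta)$ are smooth and
positive on $(0,\infty)$.

Suppose that $z\to z_\pm$ as $x\to\pm\infty$. One expects the large-time
behavior to be dictated by the Riemann problem for the Euler system with data
$z_\pm$. Its solution generally contains a \emph{contact discontinuity}, across
which the pressure is continuous while the density and the temperature jump.
Heat conduction spreads this jump into a self-similar layer
$\Theta=\vartheta(x/\sqrt t)$, the viscous contact wave. Large jumps are common,
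for instance between burnt and fresh gas, and this raises two questions.

\begin{enumerate}
\item[Q1] Is a viscous contact wave of arbitrary strength stable, alone or in
the company of rarefaction waves of arbitrary strength?
\item[Q2] Does it withstand large perturbations?
\end{enumerate}

We answer both questions positively, in the sense of Theorems \ref{th1} and
\ref{th2}. The difficulty is that the energy estimate for a perturbation $f$
contains a term of the form
\begin{equation}
\frac Ct\int_{\mathbb R}e^{-\alpha x^2/t}|f|^2dx .
\label{bad}
\end{equation}
This term scales like the dissipation, and Gr\"onwall's lemma turns it into a
growth $t^C$. The constant $C$ is small for a weak wave. For a strong wave it is
not, and widening the layer does not reduce it.

\subsection{A short review of known results}

\subsubsection{Stability of wave patterns}

\paragraph{Rarefaction waves}
For barotropic gases, Matsumura and Nishihara \cite{MN} proved stability for
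large data. For NSF, weak rarefactions were treated in \cite{KMN,LX}. Nishihara,
Yang and Zhao \cite{NYZ} dealt with strong ones, starting from a sufficiently
flat profile. For an ideal gas, their perturbations are small unless $\gamma$ is
close to $1$.

\paragraph{Weak contact waves}
The stability of a weak viscous contact wave on the line is due to Huang,
Matsumura and Xin \cite{HMX} and to Huang, Xin and Yang \cite{HXY}. Huang, Li and
Matsumura \cite{HLM} added weak rarefactions. They introduced a heat-kernel
inequality which bounds \eqref{bad} by the dissipation, so that it is absorbed
when $C$ is small. The results closest to ours are those of Huang and Wang
\cite{HW}, who allow large $H^1$ perturbations for every $\gamma>1$, and of Wang
and Zhang \cite{WZ}, who recently extended this to $\mu\propto\theta^a$,
$\kappa\propto\theta^b$ with $a$ small. Both require small wave strengths. So does
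the work of Kang, Vasseur and Wang \cite{KVW} on patterns containing a shock.

\paragraph{Strong contact waves}
Large temperature jumps are allowed in the zero dissipation limit of Ma
\cite{Ma} and in the ill-prepared low Mach number limit of \cite{HWW}, which hold
on bounded time intervals. Zheng and Zhao \cite{ZZ} and Zheng \cite{Z} have studied
the large-time problem for a single contact wave with a large jump, using a
specially prepared solution of the diffusion equation in place of the
self-similar one. We know of no result on the line for a strong contact wave
combined with rarefactions, even under small perturbations. (The name contact wave
is also given to shear layers in barotropic flows, which pose a different problem.)

\subsubsection{Bounds for the density and effective unknowns}

From the paper of Burtea and Haspot \cite{BH} on the vanishing
capillarity limit we take one idea, which is to integrate the
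momentum equation over unit mass intervals and to read the result as a damped
equation for the density, whose coefficients are controlled by the energy alone.
This device goes back to Kazhikhov and Shelukhin \cite{KS}, and it was localized
for NSF by Jiang \cite{J}. Since the resulting bounds involve no derivative of
the solution, they allow us to close a continuity argument for large data.

Our proof also resembles theirs in that it corrects an unknown by the gradient of another one, with a
coefficient chosen so that the leading coupling disappears and a scalar parabolic
equation remains. In \cite{BH} the corrected unknown is the velocity and the
coupling is the capillarity. Here we correct the potential temperature by a
velocity gradient, and the coupling that we remove is the one with the pressure.

We also use the effective velocity of Kanel \cite{Ka} and Bresch and Desjardins
\cite{BD}, and the treatment of high temperatures of Li and Liang \cite{LL}.

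\subsection{Main results}

\subsubsection{The structure of the wave pattern}

Our only assumption on the end states is the following.
\begin{itemize}
\item[(R)] There are states $z^m_\pm=(v^m_\pm,u^m,\theta^m_\pm)$ with the same
velocity $u^m$ and the same pressure $p^m$, such that $z_-$ is joined to $z^m_-$
by a centered $1$-rarefaction $z^r_-(x/t)$ of the Euler system, and $z^m_+$ is
joined to $z_+$ by a centered $3$-rarefaction $z^r_+(x/t)$. All the volumes and
temperatures are positive and finite.
\end{itemize}
Any of the three waves may be absent. We normalize $u^m=0$ and $p^m=1$ by a
Galilean transformation and by the change $(x,v)\to(x/p^m,p^mv)$, which divides
$\mu$ and $\kappa$ by $p^m$.

Let $d(\theta)=\kappa(\theta)/(c_p\theta)$ and $\xi=x/\sqrt t$. By \cite{vDP}, for
any $\theta^m_\pm>0$ the problem
\begin{equation}
(d(\vartheta)\vartheta')'+\tfrac12\xi\vartheta'=0,\qquad
\vartheta(\pm\infty)=\theta^m_\pm,
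\label{profile}
\end{equation}
has a unique solution, and this solution is monotone. Put
$\Theta(t,x)=\vartheta(\xi)$. The viscous contact wave and the full pattern are
\[
z^c=\big(\Theta,\ d(\Theta)\Theta_x,\ \Theta\big),\qquad
\bar z=z^c+(z^r_--z^m_-)+(z^r_+-z^m_+).
\]
We prescribe the data at a time $\tau>0$:
\begin{equation}
z(\tau)=z_0=(v_0,u_0,\theta_0).
\label{data}
\end{equation}
Since \eqref{NSF} is autonomous, $\tau$ only fixes the width of the pattern with
which $z_0$ is compared.

\subsubsection{Statement of the main results}

\begin{theorem}
\label{th1}
Assume (R) and let $\mu,\kappa$ be positive constants. For every $M\geq1$ there
exist $\tau_0$ and $C$ with the following property. If $\tau\geq\tau_0$ and
\begin{equation}
\|z_0-\bar z(\tau)\|_{H^1}\leq M,\qquad v_0\geq1/M,\qquad\theta_0\geq1/M,
\label{M}
\end{equation}
then \eqref{NSF}, \eqref{data} has a unique global strong solution. It satisfies
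\[
C^{-1}\leq v,\theta\leq C,\qquad\|z(t)-\bar z(t)\|_{H^1}\leq C
\qquad\text{for all }t\geq\tau,
\]
and
\begin{equation}
\lim_{t\to\infty}\Big(\|z(t)-\bar z(t)\|_{L^\infty}
+\|\partial_x(z-\bar z)(t)\|_{L^2}\Big)=0.
\label{conv}
\end{equation}
\end{theorem}

The second result covers in particular the Chapman-Enskog laws
$\mu,\kappa\propto\theta^b$, for every exponent $b$.

\begin{theorem}
\label{th2}
Assume (R) and let $\mu,\kappa$ be smooth positive functions of $\theta$. There
exist $\varepsilon_0,\tau_0,C>0$ such that, if $\tau\geq\tau_0$ and
$\|z_0-\bar z(\tau)\|_{H^1}\leq\varepsilon_0$, then \eqref{NSF}, \eqref{data} has a
unique global strong solution. It satisfies \eqref{conv} and
\[
\sup_{t\geq\tau}\|z(t)-\bar z(t)\|_{H^1}^2\leq
C\big(\|z_0-\bar z(\tau)\|_{H^1}^2+\tau^{-1/12}\big).
\]
\end{theorem}

\begin{remark}
The strengths of the three waves, the exponent $\gamma$ and the Prandtl number
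are arbitrary. The perturbation need not be integrable, and no condition is put
on its mass.
\end{remark}

\begin{remark}
The pattern $\bar z$ is not a solution of \eqref{NSF}. For strong waves it becomes
an approximate solution only at large times, whence the condition
$\tau\geq\tau_0$. It plays the role of the flatness condition of \cite{NYZ}. In
Theorem \ref{th1}, $\tau_0$ depends on $M$, so we do not prove that \emph{every}
solution with end states $z_\pm$ converges. The theorem does give an alternative
for every global strong solution: either \eqref{conv} holds, or
$\|z-\bar z\|_{H^1}+\|1/v\|_{L^\infty}+\|1/\theta\|_{L^\infty}\to\infty$ as $t\to\infty$.
\end{remark}

By scaling we obtain a zero dissipation limit which is global in time.

\begin{corollary}
\label{cor}
Assume (R). There are global solutions $z^\varepsilon$ of \eqref{NSF} with
coefficients $\varepsilon\mu,\varepsilon\kappa$ such that $z^\varepsilon$,
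$1/v^\varepsilon$ and $1/\theta^\varepsilon$ are bounded independently of
$\varepsilon$ and, as $\varepsilon\to0$, $z^\varepsilon$ converges to the Riemann
solution uniformly on $\{t\geq a,\ |x|\geq a\sqrt t\}$ for every $a>0$.
\end{corollary}

\section{Proof of the main results}

The plan is as follows. We assume that the perturbation is bounded by a large
number $N$ on some time interval, and we prove bounds that do not depend on $N$
when $\tau$ is large.

The main task is to control \eqref{bad} \emph{by the initial data, without
absorbing it in the dissipation}. We split the perturbation into a pressure part
and an entropy part. Sound crosses the layer in a time of order $\sqrt t$, which
is too short for \eqref{bad} to amplify it (Section \ref{s:sound}). The entropy
part stays in the layer. After a correction it solves the linearized diffusion
equation, which has a decreasing weighted energy whatever the amplitude
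(Section \ref{s:heat}). Up to that point $\mu$ and $\kappa$ may depend on $\theta$.
The density is bounded in Section \ref{s:density}, and the derivatives are
estimated in Section \ref{s:H1}.

We write $\|\cdot\|$ for the norm of $L^2(\mathbb R)$. Integrals without limits are
taken in $x$ over $\mathbb R$.

\subsection{Existence of strong solutions in finite time}

We first smooth the corners of the rarefactions. Let
$j\in C_c^\infty(-1,1)$ be nonnegative with integral $1$, and set
\[
\tilde z=(V,U,T)=z^c+j*(z^r_--z^m_-+z^r_+-z^m_+),\qquad P=T/V,\qquad
U^r=j*(u^r_-+u^r_+),
\]
the convolution being in $x$. Then $V_t=U_x$ and
$\|\tilde z-\bar z\|_{H^1}\leq Ct^{-1/2}$, so it suffices to prove the theorems with
$\tilde z$ in place of $\bar z$. With $\tilde\mu=\mu(T)$ and
$\tilde\kappa=\kappa(T)$, define the residuals $F,G$ by
\[
U_t+P_x=(\tilde\mu U_x/V)_x-F,\qquad
c_vT_t+PU_x=(\tilde\kappa T_x/V)_x+\tilde\mu U_x^2/V-G.
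\]
Equation \eqref{profile} shows that $d(\vartheta)\vartheta'$ is a constant multiple of
\begin{equation}
\chi(\xi)=\exp\Big(-\int_0^\xi\frac{y\,dy}{2d(\vartheta(y))}\Big).
\label{chi}
\end{equation}
Hence there is $\alpha>0$ such that, on $\pm\xi\geq0$, the function
$\vartheta-\theta^m_\pm$ and each of its derivatives are $O(e^{-2\alpha\xi^2})$. We put
\[
\omega=e^{-\alpha\xi^2},\qquad\Omega=U^r_x+\omega/t.
\]

\begin{lemma}
\label{l:profile}
There is $c_0>0$ such that, for $t$ large, $V,T\geq c_0$ everywhere and
$\tilde z=z^c$, $P=1$ in the central zone $|x|\leq c_0t$. Moreover $U^r_x\geq0$,
$\|\Omega\|_{L^\infty}+\|\Omega\|^2\leq C/t$, and
\begin{gather*}
|\tilde z_t|+|U_x|+|P_x|\leq C\Omega,\qquad
|\tilde z_x|\leq C(t^{-1/2}\omega+U^r_x),\\
|U_x-U^r_x|+|c_vT_t+PU^r_x|\leq C(\omega/t+t^{-2}),\\
|\tilde z_{xx}|+|\tilde z_x|^2\leq C\omega/t+E,\qquad|F|+|G|\leq E,
\end{gather*}
for a function $E$ with $\|E\|_{L^1}+\|E\|_{L^\infty}\leq C/t$.
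\end{lemma}

\textit{Proof of Lemma \ref{l:profile}:} Each rarefaction is a Lipschitz,
piecewise smooth function of $x/t$, which varies only on a compact interval not
containing $0$. It satisfies $|z^r_t|+|z^r_x|\leq Cu^r_x\leq C/t$, and $z^r_{xx}$
is a measure of mass $O(1/t)$. In the central zone only $z^c$ is present, and
\eqref{profile} gives $|F|+|G|\leq Ct^{-3/2}\omega$. For $\pm x\geq c_0t$, the
difference $\tilde z-j*z^r_\pm$ and its derivatives are $O(e^{-ct}\omega)$. There
the dissipative terms are $O(1/t)$ in $L^1\cap L^\infty$. The Euler terms leave
commutators $j*(A(z^r)z^r_x)-A(j*z^r)\,j*z^r_x$ with $A$ smooth, which are
$O(t^{-2})$ on a set of length $O(t)$ and vanish elsewhere. All the bounds
follow. $\Box$

\medskip
Let $f=(\phi,\psi,\zeta)=z-\tilde z$. By a strong solution on $[\tau,t_*]$ we mean
a solution with $v,\theta>0$, $f\in C([\tau,t_*];H^1)$ and
$f_t,\psi_{xx},\zeta_{xx}\in L^2(\tau,t_*;L^2)$. We use the classical local theory:
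such a solution exists and is unique for a short time, and it can be continued as
long as $\|f\|_{H^1}+\|1/v\|_{L^\infty}+\|1/\theta\|_{L^\infty}$ stays bounded. This
follows from the usual iteration with frozen coefficients, which is bounded in the
above class and contracts in $L^2$; see \cite{AKM}, and \cite{WZ} for $H^1$
solutions with temperature-dependent coefficients.

\subsection{The equations of the perturbation}

We have
\begin{equation}
\left\{
\begin{array}{l}
\phi_t=\psi_x,\\[2pt]
\psi_t+(p-P)_x=(\mu\psi_x/v+r_1)_x+F,\\[2pt]
c_v\zeta_t+p\psi_x+(p-P)U_x=(\kappa\zeta_x/v+r_2)_x+\mu\psi_x^2/v+r_3+G,
\end{array}
\right.
\label{pert}
\end{equation}
where
\[
r_1=\Big(\frac\mu v-\frac{\tilde\mu}V\Big)U_x,\qquad
r_2=\Big(\frac\kappa v-\frac{\tilde\kappa}V\Big)T_x,\qquad
r_3=\Big(\frac{2\mu\psi_x}v+r_1\Big)U_x.
\]
From now on we assume \eqref{M}, and that for some $N\geq1$
\begin{equation}
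\sup_{[\tau,t_*]}\Big(\|f\|_{H^1}^2+\|1/v\|_{L^\infty}+\|1/\theta\|_{L^\infty}\Big)
+\int_\tau^{t_*}\|f_x\|^2dt\leq N.
\tag{$H_N$}\label{HN}
\end{equation}
The constants $c,C>0$ depend on the gas, on $z_\pm$ and on $M$. The constants
$C_N$ may also depend on $N$. None of them depends on $\tau$ or $t_*$. We write
$O_r(a)$ for a function whose $L^r(\mathbb R)$ norm is at most $C_Na$. Set
\[
\delta(t)=\|f_x(t)\|+t^{-1/2},\qquad\text{so that}\qquad
\delta\leq C_N,\quad\|f\|_{L^\infty}\leq C_N\delta^{1/2}.
\]
Since $|\tilde z_x|\leq Ct^{-1/2}$, the chain rule gives the following for a smooth
function $B(f,\tilde z)$:
\begin{equation}
\begin{array}{ll}
B=O_2(1),\ \ \partial_xB=O_2(\delta)&\text{if $B$ vanishes at $f=0$},\\[2pt]
\partial_xB=O_1(\delta)&\text{if $B$ vanishes to second order at $f=0$}.
\end{array}
\label{chain}
\end{equation}
We denote by $\cR$ any function of the form
$C_N(t^{-1/3}\delta^{3/2}+t^{-1/8}\delta^2)$. By \eqref{HN} and H\"older's inequality,
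\begin{equation}
\int_\tau^{t_*}\cR\,dt\leq C_N\tau^{-1/12}.
\label{R}
\end{equation}
We will often use that
\begin{equation}
\frac{C_N}t\int\big(|f|^3+|f||f_x|\big)+C_N\int E|f|+\frac{C_N}{t^2}
\leq\frac{C_N}t\,\delta^{1/2}\leq\cR.
\label{cubic}
\end{equation}

\subsection{Basic energy estimate}

With $\Phi(y)=y-1-\log y$, let $\eta=\frac12\psi^2+T\Phi(v/V)+c_vT\Phi(\theta/T)$ be
the relative entropy, and put
\[
\cE=\int\eta,\qquad
\cD=\int\Big(\frac{\mu T}{v\theta}\psi_x^2+\frac{\kappa T}{v\theta^2}\zeta_x^2\Big),\qquad
\cG=\int\Omega\,(\phi^2+\zeta^2).
\]

\begin{proposition}
\label{p:entropy}
We have
\begin{equation}
\cE'+\tfrac12\cD+c\,\cG\leq\frac Ct\int\omega(\phi^2+\zeta^2)+\cR.
\label{entropy}
\end{equation}
\end{proposition}

\textit{Proof of Proposition \ref{p:entropy}:} Regard $\eta$ as a function of
$(f,V,T)$. Multiply the equations \eqref{pert} by $P-T/v$, $\psi$ and $\zeta/\theta$
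respectively, and integrate. Since $(P-T/v)+(p-P)-p\zeta/\theta=0$, and since the
terms containing $r_1,r_3,F,G$ fall under \eqref{cubic}, we get
\[
\cE'+\int\frac{\mu T}{v\theta}\psi_x^2
+\int\Big(\frac{\kappa\zeta_x}v+r_2\Big)\frac{T\zeta_x-T_x\zeta}{\theta^2}
\leq\int\Big(V_t\,\partial_V\eta+T_t\,\partial_T\eta-\frac\zeta\theta(p-P)U_x\Big)+\cR.
\]
By Young's inequality, the last integrand on the left is at least
\[
\frac{\kappa T}{2v\theta^2}\zeta_x^2-(C+C_N|f|)\,T_x^2(\phi^2+\zeta^2),
\]
and $T_x^2\leq C(\omega/t+t^{-2})$. On the right, \eqref{cubic} allows us to keep
only the part which is quadratic in $f$. With $a=\phi/V$ and $b=\zeta/T$, this part is
\[
-PV_t\,a^2+\tfrac12T_t\,(a^2-c_vb^2)-PU_x\,b(b-a).
\]
By Lemma \ref{l:profile} it equals $-\frac12PU^r_x\big((b-a)^2+\gamma a^2\big)$, up to
an error bounded by $C(\omega/t+t^{-2})(a^2+b^2)$. This gives \eqref{entropy}. $\Box$

\subsection{Local decay of the pressure}
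\label{s:sound}

Let
\[
\pi=\frac{\zeta-P\phi}V,\qquad\text{so that}\qquad
p-P=\frac Vv\pi=\pi-\frac{\pi\phi}v,
\]
and put $\cA=\int\omega\pi^2$. The next proof uses a multiplier of Morawetz type. The
escape of sound plays a similar role in the low Mach number limit \cite{MS,HWW}.

\begin{proposition}
\label{p:sound}
We have $\displaystyle\int_\tau^{t_*}t^{-5/6}\cA\,dt\leq C_N\tau^{-1/12}$.
\end{proposition}

\textit{Proof of Proposition \ref{p:sound}:} We claim that
\begin{equation}
\psi_t+\pi_x=\partial_xO_2(\delta)+O_1(\delta),\qquad
\pi_t+\frac{\gamma P}V\psi_x=\partial_xO_2(\delta)+O_1(\delta).
\label{acoustic}
\end{equation}
Indeed, the fluxes $\mu\psi_x/v+r_1$ and $\kappa\zeta_x/v+r_2$ in \eqref{pert} are
$O_2(\delta)$. Moving $1/V$ inside the derivative costs $O_1(\delta)$, because
$\|V_x\|\leq C$. The remaining terms are bounded by multiples of
$|(\pi\phi/v)_x|$, $|f||\psi_x|$, $\psi_x^2$, $\Omega|f|$, $|r_3|$ and $E$, all of which
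are $O_1(\delta)$.

Choose $\Lambda\geq1$ with $|\vartheta'|/\vartheta\leq\Lambda e^{-\alpha\xi^2}$, and set
\[
k(t,x)=t^{-1/3}\exp\Big(\Lambda\int_{-\infty}^\xi e^{-\alpha y^2}dy\Big).
\]
Then $t^{-1/3}\leq k\leq Ct^{-1/3}$, $|k_t|\leq Ct^{-4/3}$ and
$k_x=\Lambda t^{-1/2}\omega k$. The functions $k\psi$ and $k\pi$ are
$O_\infty(t^{-1/3}\delta^{1/2})$, and their $x$-derivatives are $O_2(t^{-1/3}\delta)$.
Therefore \eqref{acoustic} yields
\[
\frac d{dt}\int k\psi\pi\geq\frac12\int k_x\pi^2
+\frac\gamma2\int\Big(\frac{kP}V\Big)_x\psi^2-\cR.
\]
In the central zone $(kP/V)_x=(k/\Theta)_x\geq0$ by the choice of $\Lambda$.
Elsewhere $(kP/V)_x\geq-Ct^{-4/3}$. Thus
\[
\tfrac12t^{-5/6}\cA\leq\frac d{dt}\int k\psi\pi+\cR.
\]
We integrate in time, using \eqref{R} and $|\int k\psi\pi|\leq C_N\tau^{-1/3}$. $\Box$

\subsection{Bounds for the effective temperature}
\label{s:heat}

In this section $d$ without an argument means $d(\vartheta(\xi))$. The linearization
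of the diffusion equation around $\Theta$ is $W_t=(dW)_{xx}$. We first show that it
has a self-similar solution which is bounded above and below, for any amplitude.

\begin{lemma}
\label{l:weight}
There is a smooth function $W(\xi)$ with $c\leq W\leq C$ such that $n=dW$ satisfies
\begin{equation}
n''+\tfrac12\xi W'=0,\qquad\xi W+2n'=Z(\xi):=\int_0^\xi W,\qquad
|n'|\leq Ce^{-c\xi^2}.
\label{weight}
\end{equation}
\end{lemma}

\textit{Proof of Lemma \ref{l:weight}:} Solve the linear system
\[
Z'=n/d,\qquad2n'=Z-\xi n/d,\qquad Z(0)=0,\quad n(0)=1,
\]
and put $W=n/d$. The two identities in \eqref{weight} follow. We argue on
$\xi\geq0$, the other half-line being symmetric. At a first zero of $n$ we would
have $Z>0$, hence $n'>0$, which is impossible. So $n>0$.

With $\chi$ from \eqref{chi}, the first identity reads
$(n'/\chi)'=\xi n\,d_\xi/(2d^2\chi)$. Since $|d_\xi|\leq C\chi$ and $n'(0)=0$,
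\[
|n'(\xi)|\leq C\xi^2\chi(\xi)\max_{[0,\xi]}n.
\]
By Gr\"onwall's lemma $n$ is bounded. Hence $n'$ has Gaussian decay and $n$ has a
limit at $+\infty$. If this limit were $0$, then $n$ would have Gaussian decay and
$Z=\xi W+2n'$ would tend to $0$. This is absurd, because $Z$ increases from $Z(0)=0$.
$\Box$

\medskip
Put $b=p^{-1/c_p}$ and $\tilde b=P^{-1/c_p}$. The potential temperature $b\theta$
is a function of the entropy alone. We introduce its perturbation $q$ and the
\emph{effective temperature} $Q$:
\[
q=b\theta-\tilde bT,\qquad Q=j_h*\big(q+(\nu\psi)_x\big),\qquad
\nu=\frac{\tilde b\tilde\kappa}{c_p^2},\qquad
j_h=\frac1hj\Big(\frac\cdot h\Big),\qquad h=t^{1/4}.
\]
The scale $h$ is large compared with the viscous scale and small compared with
the width of the layer. By \eqref{chain},
\begin{equation}
Q=O_2(1),\qquad Q_x=O_2(\delta),\qquad Q-q=O_2(h\delta).
\label{Qsize}
\end{equation}
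Expanding $\theta=(b\theta)\,p^{1/c_p}$ we also find
\begin{equation}
\zeta=P^{1/c_p}q+\frac T{c_pP}\pi+B(f,\tilde z),\qquad\phi=\frac{\zeta-V\pi}P,
\label{invert}
\end{equation}
where $B$ vanishes to second order at $f=0$. Finally, let
\[
m=P\,d(T)/d(\Theta),\qquad\beta(t)=t^{-1}+t^{-1/2}\cA^{1/2}.
\]
Note that $c\leq m\leq C$, that $|m_x|\leq C/t$, and that $m=1$ in the central zone.

\begin{lemma}
\label{l:Q}
The effective temperature satisfies
\begin{equation}
Q_t=\big(m(dQ)_x\big)_x+\partial_xO_2\big(t^{-1/8}\delta+\beta\big)
+O_2\big(t^{-1/8}\delta^2+t^{-1/2}\beta\big).
\label{Qeq}
\end{equation}
\end{lemma}

\textit{Proof of Lemma \ref{l:Q}:} \emph{Step 1: the equation of $q$.} Let
$J=\kappa\theta_x/v$ and $\tilde J=\tilde\kappa T_x/V$. From \eqref{NSF} and the
definition of $G$,
\[
c_p(b\theta)_t=b\,(J_x+\mu u_x^2/v),\qquad
c_p(\tilde bT)_t=\tilde b\,(\tilde J_x+\tilde\mu U_x^2/V-G).
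\]
The functions $u_x^2$, $U_x^2$ and $G$ are $O_1(\delta^2)$. Next,
\[
bJ_x-\tilde b\tilde J_x=\big(b(J-\tilde J)\big)_x-b_x(J-\tilde J)+(b-\tilde b)\tilde J_x.
\]
Both $J-\tilde J$ and $b_x$ are $O_2(\delta)$; for $b_x$ we use
$\|P_x\|\leq Ct^{-1/2}$. Moreover $|b-\tilde b|\leq C_N|\pi|$ and
$|\tilde J_x|\leq C(\omega/t+E)$. Hence
\begin{equation}
c_pq_t=\big(b(J-\tilde J)\big)_x+O_1(\delta^2)+O_2(t^{-1/2}\beta).
\label{q1}
\end{equation}

\emph{Step 2: the flux.} Let $K$ be a primitive of $\theta\mapsto d(\theta)$. Then
$J=c_p\,p\,K(\theta)_x$, so that
\[
c_p^{-1}b(J-\tilde J)=bp\,\big(K(\theta)-K(T)\big)_x+b\,(p-P)K(T)_x.
\]
By Lemma \ref{l:profile}, any term bounded by $C_N|\tilde z_x||\pi|$ is
$O_2(\beta)$. This disposes of the last term. In the first one, \eqref{chain} and
\eqref{invert} allow us, at the cost of $O_1(\delta)$, to replace $bp$ by $\tilde bP$
and $K(\theta)-K(T)$ by
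\[
d(T)P^{1/c_p}q+\frac{\tilde\kappa}{c_p^2P}\,\pi.
\]
The function $P^{1/c_p}d(T)/d(\Theta)$ equals $1$ in the central zone, so its
$x$-derivative is $O(1/t)$ everywhere. We obtain
\begin{equation}
c_p^{-1}b(J-\tilde J)=m(dq)_x+\nu\pi_x+O_1(\delta)+O_2(\beta).
\label{q2}
\end{equation}

\emph{Step 3: removal of the pressure.} We have $|\nu_t|\leq C/t$ and
$\|\nu_x\|\leq C$, so the first equation in \eqref{acoustic} gives
\[
(\nu\psi)_t=-\nu\pi_x+\partial_xO_2(\delta)+O_1(\delta)+O_2(1/t).
\]
We differentiate this in $x$ and combine it with \eqref{q1} and \eqref{q2}. The term
$\nu\pi_x$ cancels:
\[
\big(q+(\nu\psi)_x\big)_t
=\partial_x\Big[m(dq)_x+\partial_xO_2(\delta)+O_1(\delta)+O_2(\beta)\Big]
+O_1(\delta^2)+O_2(t^{-1/2}\beta).
\]

\emph{Step 4: averaging.} We convolve with $j_h$ and use
\[
\|j_h*w\|\leq Ch^{-1/2}\|w\|_{L^1},\qquad\|j_h*w_x\|\leq Ch^{-1}\|w\|,\qquad
\|j_h*(aw)-a\,j_h*w\|\leq Ch\|a_x\|_{L^\infty}\|w\|.
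\]
The first two inequalities put the error terms in the form stated in \eqref{Qeq}.
Write $m(dq)_x=md\,q_x+md_x\,q$, where $|(md)_x|\leq Ct^{-1/2}$ and
$|(md_x)_x|\leq C/t$. The third inequality gives
\[
j_h*\big(m(dq)_x\big)=m(d\,j_h*q)_x+O_2(t^{-1/4}\delta).
\]
The difference $Q-j_h*q$ is $O_2(\delta)$ and its derivative is $O_2(\delta/h)$, so
we may replace $j_h*q$ by $Q$ with the same error. Finally
$\partial_tj_h=-\frac1{4t}\partial_x(xj_h)$ contributes $\partial_xO_2(t^{-3/4})$, and
$t^{-3/4}\leq t^{-1/4}\delta$. $\Box$

\medskip
We can now prove the central estimate of the paper. Measuring a solution of a linear
equation against a positive one is the principle of the general relative entropy
\cite{MMP}. The increasing weight $\varphi$ below plays the role of the heat-kernel
inequality of \cite{HLM}.

\begin{proposition}
\label{p:key}
We have
\begin{equation}
\sup_{[\tau,t_*]}\cE+\int_\tau^{t_*}(\cD+\cG)\,dt\leq
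C\|f(\tau)\|_{H^1}^2+C_N\tau^{-1/12}.
\label{key}
\end{equation}
\end{proposition}

\textit{Proof of Proposition \ref{p:key}:} Let $g=Q/W(\xi)$, so that $dQ=ng$. Fix a
nonnegative $\varphi_0\in C_c^\infty(1,2)$ with integral $1$, and put
$\varphi=1+\epsilon\int_{-\infty}^\xi\varphi_0$, with $\epsilon\in(0,1)$ to be chosen. For
$\tau$ large, $\varphi_x$ is supported in the central zone.

We multiply \eqref{Qeq} by $\varphi g$. By \eqref{Qsize}, the error terms contribute
at most
\[
C_N(t^{-1/8}\delta^2+\beta\delta)\leq\cR+C_Nt^{-5/6}\cA=:\cR_1,
\]
where we used $t^{-1/2}\cA^{1/2}\delta\leq t^{-5/6}\cA+t^{-1/6}\delta^2$. By
Proposition \ref{p:sound}, $\cR_1$ also satisfies \eqref{R}. Since $W_t=n_{xx}$,
\begin{align*}
\frac12\frac d{dt}\int\varphi Wg^2
&\leq-\int m(\varphi g)_x(ng)_x+\frac12\int n_x(\varphi g^2)_x
+\frac12\int\varphi_tWg^2+\cR_1\\
&=-\int m\varphi n\,g_x^2-\int\varphi_xn\,gg_x
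+\frac12\int(\varphi_tW-\varphi_xn_x)g^2+\int(1-m)\varphi n_xgg_x+\cR_1.
\end{align*}
The last integral is $O(C_Ne^{-ct})$, because $m=1$ in the central zone. By
\eqref{weight},
\[
\varphi_tW-\varphi_xn_x=-\frac\epsilon{2t}\varphi_0(\xi)Z(\xi)\leq-\frac{c\epsilon}t\varphi_0(\xi).
\]
Also $|\varphi_xngg_x|\leq\frac12m\varphi ng_x^2+C\epsilon^2t^{-1}\varphi_0(\xi)g^2$.
Fixing $\epsilon$ small, independently of $N$, we arrive at
\begin{equation}
\frac d{dt}\int\varphi Wg^2+c\|g_x\|^2+\frac ct\int\varphi_0(\xi)g^2\leq\cR_1.
\label{g}
\end{equation}
Now integrate the inequality $g(x)^2\leq2g(y)^2+2|x-y|\,\|g_x\|^2$ against
$\omega(t,x)\varphi_0(y/\sqrt t)\,dx\,dy$. This gives
\[
\frac1t\int\omega g^2\leq\frac Ct\int\varphi_0(\xi)g^2+C\|g_x\|^2.
\]
On the other hand, \eqref{invert}, \eqref{cubic} and \eqref{Qsize} imply
\[
\frac1t\int\omega(\phi^2+\zeta^2)\leq\frac Ct\int\omega(q^2+\pi^2)+\cR
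\leq\frac Ct\int\omega g^2+\cR_1.
\]
Together with \eqref{g}, these two inequalities yield
\[
\int_\tau^{t_*}\frac1t\int\omega(\phi^2+\zeta^2)\,dx\,dt\leq C\|Q(\tau)\|^2+C_N\tau^{-1/12}.
\]
We insert this bound in \eqref{entropy}. By \eqref{M} we have
$\cE(\tau)+\|Q(\tau)\|^2\leq C\|f(\tau)\|_{H^1}^2$, and \eqref{key} follows. $\Box$

\subsection{Upper and lower bounds for the density}
\label{s:density}

From here to the end of Section \ref{s:second}, $\mu$ and $\kappa$ are constant. We
take $\tau$ so large, depending on $N$, that each of the finitely many quantities
$C_N\tau^{-1/12}$ that we meet is at most $1$. Then
\begin{equation}
\sup_{[\tau,t_*]}\cE+\int_\tau^{t_*}(\cD+\cG+\cR)\,dt\leq C_0,
\label{C0}
\end{equation}
with $C_0$ independent of $N$.

\begin{proposition}
\label{p:density}
We have $c\leq v\leq C$ on $[\tau,t_*]\times\mathbb R$.
\end{proposition}

\textit{Proof of Proposition \ref{p:density}:} Let $I$ be any interval of length
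$1$. By \eqref{C0} and Jensen's inequality,
\begin{equation}
\int_I\big(u^2+v+\theta+|\log v|+|\log\theta|\big)\leq C,\qquad
\int_Iv\geq c,\qquad\int_I\theta\geq c.
\label{local}
\end{equation}
For $x\in I$ consider the averaged primitive
\[
A(t,x)=\frac1\mu\int_I\Big(\int_y^xu\Big)dy+\int_I\log v,\qquad|A|\leq C.
\]
The momentum equation reads $u_t=(\mu(\log v)_t-p)_x$. Integrating it from $y$ to
$x$ and averaging in $y$, we get $\mu(\log v-A)_t=p-\int_Ip$. Put
$B=e^{-A}/\int_Ive^{-A}$ and $Y=Bv$. In the equation of $Y$ the mean pressure
drops out:
\begin{equation}
\mu Y_t+\lambda(t)Y=B\theta,\qquad\lambda=\int_IB\theta,\qquad c\leq B,\lambda\leq C.
\label{damped}
\end{equation}
It remains to estimate $\theta$ on $I$. We have
$D_I:=\int_I\theta_x^2/(v\theta^2)\leq C\cD+C_N/t\leq C\cD+1$, and
\[
\operatorname*{osc}_I\log\theta\leq\Big(D_I\int_Iv\Big)^{1/2},\qquad
\operatorname*{osc}_I\sqrt\theta\leq\Big(D_I\int_Iv\theta\Big)^{1/2}.
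\]
In view of \eqref{local}, $c\leq\theta\leq C$ on $I$ when $\cD\leq1$, and
$\theta\leq C+C\cD\sup_IY$ when $\cD>1$. Then \eqref{damped} gives
\[
\sup_IY(t)\leq C+C\int_\tau^t\cD(s)\sup_IY(s)\,ds,
\]
and $Y\leq C$ by Gr\"onwall's lemma.

For $t\leq\tau+C_0+1$ we have $Y(t)\geq e^{-C(t-\tau)}Y(\tau)\geq c$. For later
times, the part of $[t-C_0-1,t]$ where $\cD\leq1$ has measure at least $1$. There
$\theta\geq c$, so Duhamel's formula for \eqref{damped} gives $Y(t)\geq c$ again. The
constants do not depend on $I$. $\Box$

\section{Estimates in the $H^1$ class}
\label{s:H1}

With \eqref{C0} and Proposition \ref{p:density} in hand, we can follow the scheme of
\cite{LL,HW}. We give the details, since the constants must not depend on $N$ and the
waves are not weak. We now know that, for every $a>0$,
\begin{equation}
\|\phi\|+\|\psi\|\leq C,\qquad
\int_{\{\zeta\leq a\}}\zeta^2+\int_{\{\zeta>a\}}\theta\leq C(a),\qquad
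\|r_2\|^2\leq C\cG.
\label{known}
\end{equation}

\subsection{The energy of the hot regions}

\begin{proposition}
\label{p:hot}
We have $\displaystyle\sup_{[\tau,t_*]}\|f\|^2
+\int_\tau^{t_*}\big(\|\psi_x\|^2+\|\zeta_x\|^2\big)dt\leq C$.
\end{proposition}

\textit{Proof of Proposition \ref{p:hot}:} Let $a=1/(2c_v)$,
$e=c_v\zeta+\psi^2/2$ and $X=1+\|(e-1)_+\|^2+\int\psi^4$. By \eqref{known} we have
$\|\zeta\|^2\leq CX$, and therefore
\[
\|(\zeta-a/2)_+\|_{L^\infty}^2\leq\int\frac{\zeta_x^2}{\theta^2}\int_{\{\zeta>a/2\}}\theta^2\leq C\cD X.
\]
The set $\{\zeta>a\}$ has bounded measure, and $\theta\leq C(\zeta-a/2)$ on it. Thus
\begin{equation}
\int_{\{\zeta>a\}}\theta^2(1+\psi^2)\leq C\cD X.
\label{hot}
\end{equation}

Let $H$ be smooth and convex, with $H=0$ on $(-\infty,a]$ and $H'=1$ on
$[2a,\infty)$. Multiplying the third equation of \eqref{pert} by
$H'(\zeta)\leq C\zeta^2$ and using \eqref{cubic}, we find
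\[
\mu\int H'(\zeta)\frac{\psi_x^2}v\leq c_v\frac d{dt}\int H(\zeta)
+\int H'(\zeta)p\psi_x+C(\cD+\cG)+\cR.
\]
Here $0\leq\int H(\zeta)\leq C$, and the integral of $\psi_x^2$ over
$\{\zeta\leq2a\}$ is at most $C\cD$. Young's inequality and \eqref{hot} then give
\begin{equation}
\int_\tau^t\|\psi_x\|^2ds\leq C+C\int_\tau^t\cD X\,ds.
\label{h1}
\end{equation}

Next we multiply the second equation of \eqref{pert} by $\psi^3$, which produces the
term $3\int(p-P)\psi^2\psi_x$. The part over $\{\zeta\leq a\}$ is at most
$C\|\psi\|_{L^\infty}^2\|\psi_x\|\leq C\|\psi_x\|^2$. On the complement we use Young's
inequality and \eqref{hot}. Hence
\begin{equation}
\frac d{dt}\int\psi^4+c\int\psi^2\psi_x^2\leq C\|\psi_x\|^2+C\cD X+\cR.
\label{h2}
\end{equation}

Finally, $e$ satisfies
\[
e_t=\Big(\frac{\kappa\zeta_x+\mu\psi\psi_x}v-p\psi+r_2+r_1\psi\Big)_x
+P_x\psi-(p-P)U_x+r_3-r_1\psi_x+G+F\psi.
\]
We multiply by $(e-1)_+\leq C_N|f|^2$. The terms outside the derivative fall under
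\eqref{cubic}, so that
\begin{equation}
\frac d{dt}\|(e-1)_+\|^2+c\int_{\{e>1\}}\zeta_x^2\leq
C\int\psi^2\psi_x^2+C\int_{\{e>1\}}\theta^2\psi^2+C\cG+\cR.
\label{h3}
\end{equation}
On $\{e>1,\ \zeta\leq a\}$ we have $|\psi|>1$, hence $\theta^2\psi^2\leq C\psi^6$. Since
$\int\psi^6\leq C\|\psi_x\|^2$, \eqref{hot} bounds the last integral in \eqref{h3} by
$C\|\psi_x\|^2+C\cD X$. Adding to \eqref{h3} a large multiple of \eqref{h2} and using
\eqref{h1}, we obtain
\[
X(t)+\int_\tau^t\Big(\|\psi_x\|^2+\int_{\{e>1\}}\zeta_x^2\Big)ds\leq C+C\int_\tau^t\cD X\,ds.
\]
By Gr\"onwall's lemma the left-hand side is bounded. On $\{e\leq1\}$ the temperature
is bounded above, so the integral of $\zeta_x^2$ over this set is at most $C\cD$. $\Box$

\subsection{The effective velocity and the second energy}
\label{s:second}

\begin{proposition}
\label{p:H1}
We have
\[
\sup_{[\tau,t_*]}\big(\|f_x\|^2+\|1/\theta\|_{L^\infty}\big)
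+\int_\tau^{t_*}\big(\|\phi_x\|^2+\|\psi_{xx}\|^2+\|\zeta_{xx}\|^2\big)dt\leq C.
\]
\end{proposition}

\textit{Proof of Proposition \ref{p:H1}:} Let $\ell=\log(v/V)$, so that
$\mu\ell_t=\mu\psi_x/v+r_1$. The effective velocity $w=\psi-\mu\ell_x$ satisfies
$w_t+(p-P)_x=F$, where
\begin{equation}
(p-P)_x=-p\ell_x+\frac1v\Big(\zeta_x-\frac{T_x}T\zeta\Big)+\frac{P_x}P(p-P).
\label{px}
\end{equation}
Consequently
\begin{align*}
\frac12\frac d{dt}\big(\|w\|^2-\|\psi\|^2\big)
&=\mu\int\ell_x\big((p-P)_x-F\big)+\int\psi_x\Big(\frac{\mu\psi_x}v+r_1\Big)\\
&\leq-c\int\theta\ell_x^2+C\int\frac{\zeta_x^2+T_x^2\zeta^2}\theta+C\|\psi_x\|^2+\cR.
\end{align*}
We have $1/\theta\leq1+1/\theta^2$ and $1/\theta\leq C+C_N|f|$, so the second integral
in the last line is at most $C(\|\zeta_x\|^2+\cD+\cG)+\cR$. It follows that
$\|\ell_x\|\leq C$ and $\int_\tau^{t_*}\!\int\theta\ell_x^2\leq C$. Since
$1\leq C(\theta+\zeta^4)$ and
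\begin{equation}
\|\zeta\|_{L^\infty}^4\leq C\|\zeta_x\|^2,
\label{z4}
\end{equation}
we also get $\int_\tau^{t_*}\|\ell_x\|^2dt\leq C$. Both bounds on $\|\ell_x\|$ carry over
to $\phi_x=v\ell_x+V_x\phi/V$.

We now multiply the last two equations of \eqref{pert} by $-\psi_{xx}$ and
$-\zeta_{xx}$. The squared $L^2$ norms of $(r_1)_x$, $(r_2)_x$, $r_3$, $(p-P)U_x$, $F$ and
$G$ are at most $C_Nt^{-1}\delta^2\leq\cR$. As $\|v_x\|\leq C$, we have
$\|v_x\psi_x\|^2\leq C\|\psi_x\|\|\psi_{xx}\|$, and likewise for $\zeta$. Using
\eqref{px} and $\|\theta\|_{L^\infty}^2\leq C(1+\|\zeta_x\|^2)$, we find
\begin{align}
\frac d{dt}\|\psi_x\|^2+c\|\psi_{xx}\|^2&\leq C\big(\|f_x\|^2+\cG\big)+\cR,\label{s1}\\
\frac d{dt}\|\zeta_x\|^2+c\|\zeta_{xx}\|^2&\leq
C\big(1+\|\psi_x\|^2\big)\|f_x\|^2+C\|\psi_x\|^3\|\psi_{xx}\|+\cR.\label{s2}
\end{align}
Integrating \eqref{s1} and then \eqref{s2} gives the bounds on $\psi$ and $\zeta$.

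It remains to bound $\theta$ from below. From \eqref{NSF},
\[
c_v\theta_t-(\kappa\theta_x/v)_x=\frac{\mu u_x^2-\theta u_x}v\geq-\frac{\theta^2}{4\mu v}\geq-C\theta^2,
\]
and the maximum principle gives
$\|1/\theta(t)\|_{L^\infty}\leq\|1/\theta(s)\|_{L^\infty}+C(t-s)$ for $s\leq t$. By
\eqref{z4} and Proposition \ref{p:hot}, there is $C_1$ independent of $N$ such that
every subinterval of $[\tau,t_*]$ of length $C_1$ contains a time $s$ with
$\|\zeta(s)\|_{L^\infty}\leq c_0/2$. At such a time $\theta\geq c_0/2$. We choose such an
$s\in[t-C_1,t]$, or $s=\tau$ if $t\leq\tau+C_1$. $\Box$

\subsection{End of proof of the main results}

\textit{Proof of Theorem \ref{th1}:} By Propositions \ref{p:density}, \ref{p:hot} and
\ref{p:H1}, there is $C_*$ independent of $N$ with the following property: if
\eqref{HN} holds and $\tau\geq\tau_0(N)$, then the left-hand side of \eqref{HN} is at
most $C_*$. We enlarge $C_*$ so that it also bounds this quantity at $t_*=\tau$, and
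we take $N=2C_*$. The left-hand side of \eqref{HN} is continuous in $t_*$, so it never
exceeds $C_*$. Hence the solution is global and obeys the stated bounds.

The function $\|f_x\|^2$ is integrable on $[\tau,\infty)$. By \eqref{s1}, \eqref{s2} and
$\phi_{xt}=\psi_{xx}$, its derivative is bounded above by an integrable function.
Therefore $\|f_x\|\to0$, and $\|f\|_{L^\infty}^2\leq\|f\|\|f_x\|\to0$. This proves
\eqref{conv}. $\Box$

\medskip
\textit{Proof of Theorem \ref{th2}:} Consider an interval $[\tau,t_*]$ on which
\[
\mathcal X:=\sup_{[\tau,t_*]}\|f\|_{H^1}^2+\int_\tau^{t_*}\|f_x\|^2dt\leq\varepsilon^2,
\]
with $\varepsilon\leq1$ so small that $v,\theta\geq c_0/2$. Then \eqref{M} and \eqref{HN}
hold with fixed $M$ and $N$, and Proposition \ref{p:key} applies. Moreover $\cE$ is
comparable to $\|f\|^2$, and $\cD$ to $\|\psi_x\|^2+\|\zeta_x\|^2$.

Since $\phi_{xt}=\psi_{xx}$, the second equation of \eqref{pert} can be written
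\[
\psi_t-\frac{\tilde\mu}V\phi_{xt}-\frac pv\phi_x=S,
\]
where
\[
|S|\leq C\Big(|\zeta_x|+|\tilde z_x|(|\phi|+|\zeta|+|\psi_x|)+|f||\psi_{xx}|+|f_x||\psi_x|\Big)
+|(r_1)_x|+|F|.
\]
Thus $\|S\|^2\leq C(\cD+\cG+\varepsilon^2\|\psi_{xx}\|^2)+\cR$. Multiplication by
$-\phi_x$ gives
\[
\frac d{dt}\int\Big(\frac{\tilde\mu}{2V}\phi_x^2-\psi\phi_x\Big)+c\|\phi_x\|^2
\leq C\big(\cD+\cG+\varepsilon^2\|\psi_{xx}\|^2\big)+\cR.
\]
The derivatives of $\mu/v$ and $\kappa/v$ are bounded in $L^2$, so the computation
leading to \eqref{s1} and \eqref{s2} gives
\[
\frac d{dt}\big(\|\psi_x\|^2+\|\zeta_x\|^2\big)+c\big(\|\psi_{xx}\|^2+\|\zeta_{xx}\|^2\big)
\leq C\big(\|\phi_x\|^2+\cD+\cG\big)+\cR.
\]
We add a small multiple of this inequality to the preceding one, and then fix
$\varepsilon$ small. In view of \eqref{key},
\[
\mathcal X+\int_\tau^{t_*}\big(\|\psi_{xx}\|^2+\|\zeta_{xx}\|^2\big)dt
\leq C\big(\|f(\tau)\|_{H^1}^2+\tau^{-1/12}\big).
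\]
The right-hand side is below $\varepsilon^2/2$ if $\varepsilon_0$ is small and $\tau_0$
is large. By continuity the solution is global and the estimate holds for all times.
The convergence \eqref{conv} follows as above. $\Box$

\medskip
\textit{Proof of Corollary \ref{cor}:} Let $z$ be the solution of Theorem \ref{th2}
with $\tau=\tau_0$ and $z_0=\bar z(\tau_0)$. Then
$z^\varepsilon(t,x)=z(\tau_0+t/\varepsilon,x/\varepsilon)$ solves the system with
coefficients $\varepsilon\mu,\varepsilon\kappa$, and it has the same pointwise bounds
as $z$. By \eqref{conv}, its distance to $\bar z(\tau_0+t/\varepsilon,x/\varepsilon)$ tends
to $0$ uniformly for $t\geq a$. The rarefactions
$z^r_\pm(x/(t+\varepsilon\tau_0))$ converge to $z^r_\pm(x/t)$ uniformly for $t\geq a$.
If in addition $|x|\geq a\sqrt t$, the similarity variable
$x/\sqrt{\varepsilon(t+\varepsilon\tau_0)}$ tends to $\pm\infty$ uniformly, so that the
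contact wave converges to $z^m_\pm$. $\Box$

\begin{thebibliography}{HWW}

\bibitem[AKM]{AKM} S. N. Antontsev, A. V. Kazhikhov, V. N. Monakhov.
\emph{Boundary Value Problems in Mechanics of Nonhomogeneous Fluids}. North-Holland, 1990.

\bibitem[BD]{BD} D. Bresch, B. Desjardins. Existence of global weak solutions for a 2D
viscous shallow water equations and convergence to the quasi-geostrophic model.
\emph{Comm. Math. Phys.} 238, 2003.

\bibitem[BH]{BH} C. Burtea, B. Haspot. Vanishing capillarity limit of the
Navier-Stokes-Korteweg system in one dimension with degenerate viscosity coefficient
and discontinuous initial density. arXiv preprint, April 2021.

\bibitem[DP]{vDP} C. J. van Duyn, L. A. Peletier. A class of similarity solutions of the
nonlinear diffusion equation. \emph{Nonlinear Anal.} 1, 1977.

\bibitem[HLM]{HLM} F. Huang, J. Li, A. Matsumura. Asymptotic stability of combination of
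viscous contact wave with rarefaction waves for one-dimensional compressible
Navier-Stokes system. \emph{Arch. Ration. Mech. Anal.} 197, 2010.

\bibitem[HMX]{HMX} F. Huang, A. Matsumura, Z. Xin. Stability of contact discontinuities
for the 1-D compressible Navier-Stokes equations. \emph{Arch. Ration. Mech. Anal.} 179, 2006.

\bibitem[HW]{HW} F. Huang, T. Wang. Stability of superposition of viscous contact wave and
rarefaction waves for compressible Navier-Stokes system. \emph{Indiana Univ. Math. J.} 65, 2016.

\bibitem[HWW]{HWW} F. Huang, T.-Y. Wang, Y. Wang. Diffusive wave in the low Mach limit for
compressible Navier-Stokes equations. \emph{Adv. Math.} 319, 2017.

\bibitem[HXY]{HXY} F. Huang, Z. Xin, T. Yang. Contact discontinuity with general
perturbations for gas motions. \emph{Adv. Math.} 219, 2008.

\bibitem[J]{J} S. Jiang. Large-time behavior of solutions to the equations of a
one-dimensional viscous polytropic ideal gas in unbounded domains.
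\emph{Comm. Math. Phys.} 200, 1999.

\bibitem[K]{Ka} Ya. I. Kanel. On a model system of equations of one-dimensional gas motion.
\emph{Differential Equations} 4, 1968.

\bibitem[KMN]{KMN} S. Kawashima, A. Matsumura, K. Nishihara. Asymptotic behavior of solutions
for the equations of a viscous heat-conductive gas. \emph{Proc. Japan Acad. Ser. A} 62, 1986.

\bibitem[KS]{KS} A. V. Kazhikhov, V. V. Shelukhin. Unique global solution with respect to time
of initial-boundary value problems for one-dimensional equations of a viscous gas.
\emph{J. Appl. Math. Mech.} 41, 1977.

\bibitem[KVW]{KVW} M.-J. Kang, A. Vasseur, Y. Wang. Time-asymptotic stability of generic
Riemann solutions for compressible Navier-Stokes-Fourier equations.
\emph{Arch. Ration. Mech. Anal.} 249, 2025.

\bibitem[LL]{LL} J. Li, Z. Liang. Some uniform estimates and large-time behavior of solutions
to one-dimensional compressible Navier-Stokes system in unbounded domains with large data.
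\emph{Arch. Ration. Mech. Anal.} 220, 2016.

\bibitem[LX]{LX} T.-P. Liu, Z. Xin. Nonlinear stability of rarefaction waves for compressible
Navier-Stokes equations. \emph{Comm. Math. Phys.} 118, 1988.

\bibitem[M]{Ma} S. Ma. Zero dissipation limit to strong contact discontinuity for the 1-D
compressible Navier-Stokes equations. \emph{J. Differential Equations} 248, 2010.

\bibitem[MMP]{MMP} P. Michel, S. Mischler, B. Perthame. General relative entropy inequality:
an illustration on growth models. \emph{J. Math. Pures Appl.} 84, 2005.

\bibitem[MN]{MN} A. Matsumura, K. Nishihara. Global stability of the rarefaction wave of a
one-dimensional model system for compressible viscous gas. \emph{Comm. Math. Phys.} 144, 1992.

\bibitem[MS]{MS} G. M\'etivier, S. Schochet. The incompressible limit of the non-isentropic
Euler equations. \emph{Arch. Ration. Mech. Anal.} 158, 2001.

\bibitem[NYZ]{NYZ} K. Nishihara, T. Yang, H. Zhao. Nonlinear stability of strong rarefaction
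waves for compressible Navier-Stokes equations. \emph{SIAM J. Math. Anal.} 35, 2004.

\bibitem[WZ]{WZ} H. Wang, R. Zhang. Global stability of superposition of viscous contact wave
and rarefaction waves for compressible Navier-Stokes system with temperature-dependent
transport coefficients and large data. arXiv:2609.24700, 2026.

\bibitem[Z]{Z} T. Zheng. Stability of a strong viscous contact discontinuity in a free boundary
problem for compressible Navier-Stokes equations. \emph{Nonlinear Anal. Real World Appl.} 25, 2015.

\bibitem[ZZ]{ZZ} T. Zheng, J. Zhao. On the stability of contact discontinuity for Cauchy problem
of compress Navier-Stokes equations with general initial data. \emph{Sci. China Math.} 55, 2012.

\end{thebibliography}

\end{document}
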